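\documentclass[notitlepage,leqno,11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\z}{\zeta}
\newcommand{\pa}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\oy}{\overline{y}}
\newcommand{\ov}{\overline}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\JJ}{\mathfrak{J}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newenvironment{pf}{\noindent{\sc Proof}.\enspace}{\hfill\rule{2mm}{2mm}\medskip}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{rems}[lem]{Remarks}

\title{Concentration on minimal submanifolds at resonance\\ for a singularly perturbed Neumann problem}
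\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\sc abstract}. Solutions of the Neumann problem for $-\e^2\Delta u+u=u^p$ in $\Om\subseteq\R^N$ which concentrate along a non-degenerate $k$-dimensional minimal submanifold of $\pa\Om$ are known to exist when $\e$ avoids certain resonant values. We prove that for $k=1$ they exist for \emph{every} small $\e$, in all dimensions and in the whole range of exponents, and that they follow the formal expansion to all orders. For each $2\le k\le N-2$ and each admissible $p$ we show that this statement is false: in a suitable convex domain, along a sequence $\e_j\to0$, no solution follows the expansion. For every $k$, the exceptional parameters in $(0,r)$ have measure smaller than any power of $r$.

\begin{center}
{\it Key Words:} Singular Perturbations, Resonance, Closed Geodesics, Analytic Bifurcation.

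\medskip
{\bf AMS subject classification: 35B25, 35B32, 35B34, 35J61}
\end{center}

\section{Introduction}

This paper deals with the resonant values of $\e$ in the problem
\begin{equation}\tag{$P_\e$}\label{pe}
\begin{cases}
-\e^2\Delta u+u=u^p,\quad u>0&\text{in }\Om,\\
\frac{\pa u}{\pa\nu}=0&\text{on }\pa\Om.
\end{cases}
\end{equation}
Here $\Om\subseteq\R^N$ is a smooth bounded domain, $\nu$ is its inner unit normal and $p>1$.

Problem \eqref{pe} describes steady states in models of chemotaxis and of pattern formation. Solutions concentrating at points have been studied since \cite{lnt,nt}, and Ni conjectured that concentration also takes place on sets of every dimension $k\le N-1$, see \cite{ni}. Malchiodi and Montenegro \cite{mm1,mm2} obtained concentration on $\pa\Om$, and Malchiodi \cite{mal} on closed geodesics of $\pa\Om$ when $N=3$. Mahmoudi and Malchiodi \cite{MM} then treated every compact embedded non-degenerate minimal submanifold $K\subseteq\pa\Om$ of dimension $k\le N-2$, for
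\begin{equation}\label{range}
1<p<\frac{N-k+2}{N-k-2}\qquad(1<p<\infty\ \text{ if }N-k\le2).
\end{equation}
This is exactly the range in which the transversal profile exists, namely the positive radial decaying solution $w$ of $-\Delta w+w=w^p$ in $\R^{N-k}$.

These theorems hold along a sequence $\e_j\to0$, or a sequence of intervals. The reason is that infinitely many eigenvalues of the linearized operator cross zero as $\e\to0$. A restriction of this type is also present in later work on interior surfaces \cite{gy}, on critical exponents \cite{dmm} and on Schr\"odinger equations, from \cite{dkw} to the recent paper \cite{dwy}. To our knowledge it has been removed only under symmetry assumptions. Our aim is to decide whether it is needed.

The solutions of \cite{MM} are corrections of a high order truncation of a formal power series attached to $K$. We construct this series again in Section \ref{s:as}. Its leading term, in Fermi coordinates $(\oy,\e\z)$ around $K$, is $w(\z-\Phi_0(\oy))$, where $\Phi_0$ is a section of the normal bundle of $K$ in $\pa\Om$. We denote by $\ov U_\e:\Om\to\R$ a sum of the series, cut off away from $K$; it is determined up to errors smaller than any power of $\e$. We say that a family of solutions $u_\e$ \emph{follows the expansion} if
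\begin{equation}\label{follow}
\|u_\e-\ov U_\e\|_{L^\infty(\Om)}\le C_I\,\e^I\qquad\text{for every }I.
\end{equation}
Such a family concentrates along $K$: for every $m$ one has (see Section \ref{s:pf})
\begin{equation}\label{conc}
u_\e(x)\le Ce^{-\frac{\dist(x,K)}{C\e}},\qquad u_\e(\oy,\e\z)\to w(\z-\Phi_0(\oy))\ \text{ in }C^m_{loc}.
\end{equation}
Our main result is that for curves no value of $\e$ has to be excluded.

\begin{thm}\label{t:1}
Let $\Om\subseteq\R^N$, $N\ge2$, be a smooth bounded domain and let $K$ be a simple closed non-degenerate geodesic of $\pa\Om$ (for $N=2$, any component of $\pa\Om$). Let $p$ satisfy \eqref{range} with $k=1$. Then there is $\e_0>0$ such that \eqref{pe} has a solution $u_\e$ for every $\e\in(0,\e_0)$, and these solutions satisfy \eqref{follow} and \eqref{conc}.
\end{thm}

It is natural to expect the same for every $k$. This turns out to be false.

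\begin{thm}\label{t:2}
Let $2\le k\le N-2$ and let $p$ satisfy \eqref{range}. There exist a smooth bounded convex domain $\Om\subseteq\R^N$, a non-degenerate totally geodesic $k$-sphere $K\subseteq\pa\Om$, an integer $m$ and a sequence $\e_j\to0$ such that $(P_{\e_j})$ has no solution $u$ with $\|u-\ov U_{\e_j}\|_{L^\infty(\Om)}\le\e_j^m$.
\end{thm}

The exceptional values are nevertheless very rare.

\begin{thm}\label{t:3}
Let $K\subseteq\pa\Om$ be a compact embedded non-degenerate minimal submanifold of dimension $k\in\{1,\dots,N-1\}$, and let $p$ satisfy \eqref{range}. There is a set $\cR$, with $|\cR\cap(0,r)|\le C_Ir^I$ for every $I$, such that for small $\e\notin\cR$ problem \eqref{pe} has solutions satisfying \eqref{follow} and \eqref{conc}.
\end{thm}

\begin{rems}\rm
(a) Theorem \ref{t:2} concerns solutions close to the formal expansion. It does not exclude solutions which have the limit profile $w$ on each normal slice but carry oscillations of size between $\e^m$ and $o(1)$. For $k\ge2$ we have not been able to decide whether solutions of this weaker kind exist for all small $\e$. The counterexample also leaves out the case $k=N-1\ge2$.

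(b) Theorem \ref{t:3} is a complement, obtained by the eigenvalue variation method of \cite{mm1,mm2,MM}. The same measure estimate was proved for constant mean curvature tubes in \cite{mmp}.
\end{rems}

Let us describe the ideas. Setting $\Om_\e=\frac1\e\Om$, we have to solve
\begin{equation}\tag{$\tilde P_\e$}\label{tpe}
S(u):=-\Delta u+u-u_+^p=0\ \text{ in }\Om_\e,\qquad\pa_\nu u=0\ \text{ on }\pa\Om_\e.
\end{equation}
The linearization of the profile equation at $w$ has one negative eigenvalue $-\lambda$, with eigenfunction $Z$. Resonance comes from the functions $f(y)Z(\z)$ with $-\Delta f\simeq\lambda f$ on $\frac1\e K$. At a resonant $\e$ the nonlinear terms decide whether the error of the approximate solution can be absorbed, much as $x^3=t$ is solvable for all small $t$ while $x^2=t$ is not.

For $k=1$ at most two modes are resonant. They are tangent to the periodic solutions found by Dancer \cite{da2}, which bifurcate from $w$. We modulate Dancer's solutions along $K$, with amplitude a high power of $\e$, and obtain a disc of approximate solutions. If their period depends on the amplitude, the phase fails to close up on some circle in this disc, and the reduced equation has non-zero degree there.

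We must therefore show that the period is not constant along Dancer's branch. When $N\ge3$ neither $w$ nor $Z$ is explicit, and we use two different arguments. For $p<\frac{N+2}{N-2}$, a branch of constant period would contradict Sullivan's theorem on real analytic sets \cite{su}. For $p\ge\frac{N+2}{N-2}$, it would force a bound on the fourth moments of the kernel of the linearization, and the kernel is too large for this bound to hold.

For $k\ge2$ three resonant waves can interact, and the reduced equation can be of the type $x^2=t$. We produce this situation with a zonal spherical harmonic. A deformation of $\pa\Om$ which vanishes to infinite order on $K$ then gives $t$ the wrong sign.

Several ingredients come from earlier work. The geometric setting, the non-oscillating expansion and the description of the resonant eigenfunctions are due to \cite{MM}; we include proofs of the versions we need. The two-scale expansion is Whitham's modulation method. A geometric analogue is the construction of Delaunay type surfaces along closed geodesics, see \cite{ma} and the introduction of \cite{mmp}. The use of analyticity in global bifurcation goes back to \cite{da1}, see also \cite{bt}. Fourth order expansions like the one in Subsection \ref{ss:super} appear in \cite{abik,fr}, and averaging over an eigenspace is in the spirit of \cite{he}.

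Section \ref{s:geom} collects preliminary material and Section \ref{s:as} contains the approximate solutions. Dancer's branch is studied in Section \ref{s:mod} and the linearized operator in Section \ref{s:lin}. Theorems \ref{t:1} and \ref{t:3} are proved in Section \ref{s:pf}, and Theorem \ref{t:2} in Section \ref{s:ex}.

\begin{center}{\bf Notation and conventions}\end{center}

\noindent - We set $n=N-k-1$, $d=n+1$, $\z=(\z',\z_d)\in\R^d_+=\R^n\times(0,\infty)$ and $\pa_i=\pa_{\z_i}$. The indices $i,j$ refer to $\z'$, the indices $\alpha,\beta$ to $K$, and $A,B$ to all $N$ coordinates. If $n=0$, everything involving $\z'$ is to be omitted.

\noindent - The circle $\T=\R/2\pi\mathbb Z$ has total mass one, $\|\cdot\|$ is the $L^2$ norm, and $\gamma=\min\{1,p-1\}$.

\noindent - $O(\e^\infty)$ means $O(\e^I)$ for every $I$. We write $\cO(t)$ for a function of $(\oy,\theta,\z)$ which is bounded, as is each of its derivatives, by a constant times $te^{-|\z|/2}$.

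\noindent - We put $R_\e=|\log\e|^2$ and $\chi_\e=\chi(|\z|/R_\e)$. Here $0\le\chi\le1$, $\chi=1$ on $[0,1]$, $\chi=0$ on $[2,\infty)$, and all positive powers of $\chi$ are smooth.

\section{Geometric and analytic background}\label{s:geom}

\subsection{Fermi coordinates and the Jacobi operator}

Let $K'\subseteq\pa\Om$ be a compact $k$-dimensional submanifold, with local coordinates $\oy=\e y$, metric $\ov g$ and a local orthonormal frame $(E_i)$ of its normal bundle in $\pa\Om$. To $(y,\z)$ we associate the point $\frac1\e x+\z_d\nu(x)$ of $\Om_\e$, where $x=\exp^{\pa\Om}_{\oy}(\e\z_iE_i)$. The coefficients of the Euclidean metric are smooth functions of $(\oy,\e\z)$. They satisfy $g_{dd}=1$, $g_{d\alpha}=g_{di}=0$ and, up to $O(\e^2|\z|^2)$,
\begin{equation}\label{metric}
\begin{gathered}
g_{\alpha\beta}=\ov g_{\alpha\beta}-2\e\Gamma^i_{\alpha\beta}\z_i+2\e\z_dH_{\alpha\beta},\qquad
g_{ij}=\delta_{ij}+2\e\z_dH_{ij},\\
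g_{\alpha i}=\e\z_j\langle\nabla_\alpha E_j,E_i\rangle+2\e\z_dH_{\alpha i},
\end{gathered}
\end{equation}
see \cite[Sections 2 and 3]{MM}. Here $H=d\nu$ and $\Gamma$ is the second fundamental form of $K'$ in $\pa\Om$. The frame can be chosen so that $\langle\nabla_\alpha E_j,E_i\rangle=0$ at a given point. The Neumann condition reads $\pa_{\z_d}u=0$ on $\{\z_d=0\}$.

The mean curvature vector of $K'$ has components ${\bf h}^i=\ov g^{\alpha\beta}\Gamma^i_{\alpha\beta}$. For a normal section $\Phi$ of $K$ let $K_{\e\Phi}=\{\exp^{\pa\Om}_{\oy}(\e\Phi(\oy))\}$. We identify its normal bundle with that of $K$, by isometries depending smoothly on the first jet of $\e\Phi$. Since $K$ is minimal,
\begin{equation}\label{jac}
{\bf h}(K_{\e\Phi})=-\e\JJ\Phi+O(\e^2),
\end{equation}
where $\JJ$ is the Jacobi operator. Non-degeneracy means that this self-adjoint elliptic operator is invertible.

\subsection{The ground state}

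We use the following facts, see \cite{kw,cgnt}. The solution $w$ on $\R^d$ is unique and decreasing in $r=|\z|$. It satisfies $w(0)>1$, $w\asymp(1+r)^{-n/2}e^{-r}$, $w'/w\to-1$ and $|\nabla^jw|\le C_jw$. The operator $\cL_0=-\Delta+1-pw^{p-1}$ on $L^2(\R^d)$ has exactly one negative eigenvalue $-\lambda$, which is simple. Its kernel is spanned by the $d$ first derivatives of $w$, and the rest of its spectrum is bounded below by a positive constant. The first eigenfunction $Z$ is radial and positive, and both $Z$ and $-Z'$ are of the form $e^{-(\sqrt{1+\lambda}+o(1))r}$. We normalize it by $\int_{\R^d_+}Z^2=1$.

Let $\mathcal S$ be the class of smooth functions on $\T\times\ov{\R^d_+}$ each of whose derivatives is bounded by $w$ times a polynomial. Set
\[
\mathcal K=\text{span}\{Z\cos\theta,\ Z\sin\theta,\ \pa_1w,\dots,\pa_nw\}.
\]
For $\omega$ near $\sqrt\lambda$ the operator $-\omega^2\pa_\theta^2+\cL_0$, with Neumann conditions, preserves $\mathcal K$. It is invertible on $\mathcal S\cap\mathcal K^\perp$, with smooth dependence on parameters. Indeed, Fourier series in $\theta$ give invertibility in $L^2$, and the decay follows by comparison with the supersolutions $r^Ce^{-r}$.

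\section{Approximate solutions to \eqref{tpe}}\label{s:as}

We work with formal power series in $\e$ and in an amplitude $a$. If $k=1$, we take for $\oy$ the arclength $s$ of $K'$ and allow a dependence on a fast phase $\theta\in\T$. Given a frequency $\omega(s)$, the operator $S$ then acts on functions of $(s,\theta,\z)$ through the substitution
\begin{equation}\label{subst}
\pa_y\ \longmapsto\ \e\pa_s+\omega\pa_\theta.
\end{equation}
If $k\ge2$ we always take $a=0$, and $\theta$, $\omega$ and the function $\rho$ below do not appear.

\subsection{The formal construction}

\begin{pro}\label{p:formal}
There are formal series in $(\e,a)$
\[
\Phi=\Phi_0+\dots,\qquad\rho=1+\dots,\qquad\omega=\sqrt\lambda+\dots,
\]
even in $a$ and with smooth coefficients on $K$, and a series
\begin{equation}\label{ansatz}
u=w+a\rho Z\cos\theta+v,
\end{equation}
such that $S(u)=0$, with Neumann conditions, in the Fermi coordinates of $K_{\e\Phi}$. The series $v$ has no constant term, and its coefficients lie in $\mathcal S\cap\mathcal K^\perp$ and are smooth in $\oy$.

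For $a=0$ the pair $(\Phi,u)$ is unique, and depends only on the Taylor series of $\pa\Om$ along $K$. For $\e=0$ the coefficients of $\rho$ and $\omega$ are constant on $K$.
\end{pro}

\begin{pf}
We write $O(\e,a)$ for a series without constant term.

\medskip\noindent$\bullet$ {\bf Step 1: solving modulo $\mathcal K$.} Fix any submanifold $K'$ and any smooth functions $\rho,\omega$ on it, with $\omega$ near $\sqrt\lambda$. Insert \eqref{ansatz} in $S$ and expand $u^p$ around $w$; the products $w^{p-j}v_1\cdots v_j$ with $v_1,\dots,v_j\in\mathcal S$ belong to $\mathcal S$. The requirement that $S(u)$ have coefficients in $\mathcal K$ determines those of $v$ recursively, by inverting $-\omega^2\pa_\theta^2+\cL_0$. Each of them depends smoothly on a finite jet of $(K',\rho,\omega)$ at $\oy$.

By uniqueness, $u$ is invariant under $(a,\theta)\mapsto(-a,\theta+\pi)$. For $a=0$ it does not depend on $\theta,\rho,\omega$. For $\e=0$ it is even in $\z'$, it depends only on the values of $a\rho$ and $\omega$, and $v=O(a^2)$. In particular the coefficient $\mathcal A$ of $Z\cos\theta$ in $S(u)$ is odd in $a$, and
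\begin{equation}\label{A}
\mathcal A=a\big(\rho(\omega^2-\lambda)+O(\e,a)\big).
\end{equation}

\noindent$\bullet$ {\bf Step 2: two conservation laws.} Let $|g|=\det g$ and $e=\frac12g^{AB}u_Au_B+\frac12u^2-\frac1{p+1}u^{p+1}$. For $D=\pa_\theta$ or $D=\pa_i$ we have
\[
\sqrt{|g|}\,S(u)Du=D(\sqrt{|g|}\,e)-\pa_A\big(\sqrt{|g|}g^{AB}u_BDu\big)
-\Big[eD\sqrt{|g|}+\tfrac12\sqrt{|g|}(Dg^{AB})u_Au_B\Big].
\]
We integrate over $\T\times\R^d_+$. The first term on the right disappears, and of the second only the part $\e\pa_{\oy_\alpha}$ remains. For $D=\pa_\theta$ the bracket vanishes, so
\begin{equation}\label{B}
\begin{gathered}
\int\sqrt{|g|}\,S(u)u_\theta=-\e\pa_s\mathcal B,\\
\mathcal B:=\int\sqrt{|g|}g^{yB}u_Bu_\theta=\frac{a^2}2\big(\omega\rho^2+O(\e,a)\big).
\end{gathered}
\end{equation}
Here we used that $\mathcal B$ is even in $a$ and vanishes for $a=0$.

For $D=\pa_i$, the flux $\int\sqrt{|g|}g^{\alpha B}u_B\pa_iu$ vanishes at $\e=0$ by parity in $\z'$, so its contribution is $O(\e^2)$. By \eqref{metric}, at a point where the frame is parallel the bracket equals
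\[
\e\sqrt{|\ov g|}\big(-{\bf h}^ie+\Gamma^{i,\alpha\beta}u_\alpha u_\beta\big)+O(\e^2).
\]
If $k=1$ then $\Gamma={\bf h}$, while if $k\ge2$ then $u_\alpha=O(\e)$. In both cases
\[
\mathcal P^i:=\int\sqrt{|g|/|\ov g|}\,S(u)\pa_iu=\e\big(\sigma_0+O(a)\big){\bf h}^i+O(\e^2),
\]
where $\sigma_0=(\frac12-\frac1{p+1})\int w^{p+1}>0$. We now take $K'=K_{\e\Phi}$ and expand again in $\e$. By \eqref{jac},
\begin{equation}\label{P}
\mathcal P=\e^2\big(-\sigma_0\JJ\Phi+G_0+O(\e,a)\big),
\end{equation}
where the normal section $G_0$ does not depend on $\Phi,\rho,\omega$.

\medskip\noindent$\bullet$ {\bf Step 3: choice of $\Phi,\rho,\omega$.} Consider the system
\[
a^{-1}\mathcal A=0,\qquad 2a^{-2}\mathcal B=\sqrt\lambda,\qquad\e^{-2}\mathcal P=0.
\]
By \eqref{A}--\eqref{P} it is a power series in $(\e,a^2)$, with leading part
\[
\rho(\omega^2-\lambda)=0,\qquad\omega\rho^2=\sqrt\lambda,\qquad\sigma_0\JJ\Phi=G_0.
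\]
This is solved by $\rho=1$, $\omega=\sqrt\lambda$, $\Phi_0=\sigma_0^{-1}\JJ^{-1}G_0$, and its linearization there is invertible on smooth data. Hence the system has a unique formal solution with this leading term.

For this solution $S(u)$ is a combination of $Z\sin\theta$ and the $\pa_iw$. It is orthogonal, with weight $\sqrt{|g|}$, to $a^{-1}u_\theta=-Z\sin\theta+O(\e,a)$ and to $\pa_iu=\pa_iw+O(\e,a)$. Thus $S(u)=0$. The assertions about $a=0$ and $\e=0$ follow from the construction.
\end{pf}

\subsection{Summation of the series}\label{ss:sum}

By Borel's lemma we realize $\Phi,\omega,u$ as smooth functions of $(\e,a)$ with the given Taylor series, and with $u$ independent of $\theta$ for $a=0$. We use $u$ only for $0\le a\le\e$ and $|\z|\le2R_\e$. There $u=w(1+O(\e R_\e^C))>0$ and $S(u)=\cO(\e^\infty)$. In the Fermi coordinates of $K_{\e\Phi(\e,0)}$ we define
\[
U_\e=\chi_\e\,u|_{a=0},\qquad\Sigma_\e=\{|\z|\le R_\e\},\qquad\ov U_\e(x)=U_\e(x/\e).
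\]
The function $U_\e$ is non-negative and satisfies the Neumann condition. Moreover $U_\e=w+\cO(\e)$ and $S(U_\e)=\cO(\e^\infty)$. We write
\begin{equation}\label{split}
S(U_\e+\phi)=S(U_\e)+L_\e\phi-\cN(\phi),\qquad L_\e=-\Delta+1-pU_\e^{p-1},
\end{equation}
where $\cN(\phi)=(U_\e+\phi)_+^p-U_\e^p-pU_\e^{p-1}\phi$. For $|\phi_1|,|\phi_2|\le1$,
\begin{equation}\label{lip}
|\cN(\phi_1)-\cN(\phi_2)|\le C(|\phi_1|+|\phi_2|)^\gamma|\phi_1-\phi_2|.
\end{equation}

In the rest of this subsection $k=1$. Let $\ell=\ell(\e,a)$ be the length of $K_{\e\Phi(\e,a)}$, and measure $s$ from the point corresponding to a fixed point of $K$. Given an integer $j$, put
\[
\vartheta(\e,a)=\int_0^\ell\omega\,ds,\qquad\tau(a)=\vartheta(\e,a)-2\pi j\e.
\]
For $z=ae^{i\theta_0}\in\mathbb C$ we define $U_{\e,z}$ as $\chi_\e u$, in the Fermi coordinates of $K_{\e\Phi(\e,a)}$, evaluated at
\begin{equation}\label{phase}
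\theta=\theta_0+\frac1\e\int_0^s\Big(\omega-\frac{\tau(a)}\ell\Big).
\end{equation}
This phase increases by $2\pi j$ around the curve. So $U_{\e,z}$ is a function on $\Om_\e$, continuous in $z$, with $U_{\e,0}=U_\e$.

The choice \eqref{phase} replaces $\omega$ by $\omega-\tau/\ell$ in \eqref{subst}. Since $u_\theta=a(-Z\sin\theta+\cO(\e))$, for $a\le\e$ and $|\tau(a)|\le\e$ we obtain
\begin{equation}\label{error}
S(U_{\e,z})=-\frac{2\sqrt\lambda}\ell\,a\,\tau(a)\big(Z\cos\theta+\cO(\e)\big)+\cO(\e^\infty),\qquad\|U_{\e,z}-U_\e\|_\infty\le Ca.
\end{equation}

Finally, since $\Phi$ and $\omega$ are even in $a$, the coefficient of $a$ in $u$ solves the linearized equation. Taking its first Fourier mode in $\theta$, we get a function $\Xi$ on the universal cover of the tube, supported in $\{|\z|\le2R_\e\}$ and satisfying the Neumann condition, with
\begin{equation}\label{Xi}
\Xi=e^{i\Theta}(Z+\cO(\e)),\qquad L_\e\Xi=e^{i\Theta}\cO(\e^\infty),\qquad\Theta=\frac1\e\int_0^s\omega|_{a=0}.
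\end{equation}
After one turn $\Xi$ is multiplied by $e^{i\vartheta(\e,0)/\e}$.

\section{A model nonlinear problem}\label{s:mod}

In this section $k=1$, so $d=N-1$. We consider
\begin{equation}\label{model}
-\lambda u_{\theta\theta}-\Delta_\z u+u=u^p,\quad u>0\qquad\text{on }\T\times\R^d.
\end{equation}
Let $X$ be the space of continuous functions which are even in $\theta$, radial in $\z$, and have finite norm $\sup|u|/w$.

\begin{pro}\label{p:iso}
For every $p$ in the range \eqref{range}, $w$ is an isolated solution of \eqref{model} in $X$.
\end{pro}

\begin{cor}\label{c:twist}
There is an integer $m_0\ge1$ such that $\pa_a^{m_0}\vartheta(0,0)\ne0$.
\end{cor}

We first reduce \eqref{model} to a scalar equation and deduce the corollary. The proposition will then follow from Lemmas \ref{l:sub} and \ref{l:super}.

\subsection{Analytic reduction}

Let $G=(-\lambda\pa_\theta^2-\Delta+1)^{-1}$. The kernel of $(1-\Delta)^{-1}$ on $\R^d$ is comparable to $w$ at infinity. Hence $G(w^q)\le C_qw$ for each $q>1$, and every solution in $X$ satisfies $\inf u/w>0$.

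The linear map $h\mapsto G(w^ph)$ is compact from bounded functions (with the symmetries of $X$) to $X$. Indeed, the part of $h$ in $\{|\z|>R\}$ contributes at most $C_qw(R)^{p-q}\|h\|_\infty$ to the norm, for $1<q<p$. For the other part we use local estimates in $\{|\z|\le R\}$, and comparison with the supersolution $w$ outside.

Writing $u^p=w^p(u/w)^p$, we see that $u\mapsto u-G(u^p)$ is real analytic on $\{u\in X:\inf u/w>0\}$, with derivative of the form identity minus compact. So the solution set of \eqref{model} is locally a finite-dimensional real analytic set.

At $w$ the kernel in $X$ is spanned by $Z\cos\theta$. The implicit function theorem gives analytic maps $t\mapsto u_t\in X$ and $t\mapsto\beta(t)\in\R$ such that
\[
-\lambda\pa_\theta^2u_t-\Delta u_t+u_t-u_t^p=\beta(t)Z\cos\theta,
\]
where $u_t-w-tZ\cos\theta$ is $O(t^2)$ and orthogonal to $Z\cos\theta$. The solutions near $w$ are the $u_t$ with $\beta(t)=0$. Thus Proposition \ref{p:iso} says that $\beta\not\equiv0$.

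\medskip\noindent{\sc Proof of Corollary \ref{c:twist}.} The Taylor coefficients of $u_t$ belong to $\mathcal S$, by local elliptic estimates. By the uniqueness in Step 1 of Proposition \ref{p:formal}, for $\e=0$ and $\omega=\sqrt\lambda$ the series $\mathcal A$ is the Taylor series of $\beta(a\rho)$. If the corollary were false, the series $\omega|_{\e=0}$, whose coefficients are constant on $K$, would equal $\sqrt\lambda$. Then $\mathcal A=0$ would give $\beta\equiv0$.\hfill\rule{2mm}{2mm}

\subsection{Subcritical exponents}

We use two facts from real analytic geometry. Compact subanalytic sets can be triangulated \cite{ha}. At every point $x$ of a real analytic set $V$, the local Euler characteristic $\chi(V,V\setminus\{x\})$ is odd \cite{su}.

\begin{lem}\label{l:sub}
If $(N-2)p<N+2$, then $\beta\not\equiv0$.
\end{lem}

\begin{pf}
Assume $\beta\equiv0$. Let $\mathcal M$ be the set of solutions in $X$ with $u_\theta<0$ on the slab $(0,\pi)\times\R^d$. Let $\cC$ be the connected component of $w$ in $\mathcal M\cup\{w\}$.

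\medskip\noindent$\bullet$ {\bf Step 1: local structure.} For $u\in\mathcal M\cup\{w\}$, the linearized Dirichlet problem on the slab has a positive null function, namely $-u_\theta$ or $Z\sin\theta$. So $0$ is its lowest eigenvalue, and it is simple and isolated. For a nearby solution $\tilde u$ the second min-max value is still positive. Hence $\tilde u_\theta$ is either zero or a first eigenfunction, and in the latter case it has a strict sign.

It follows that $\mathcal M$ is open in the solution set, and that near $w$ the set $\cC$ is the half-arc $\{u_t:t\ge0\}$. Analytic sets are locally connected by piecewise analytic arcs. Therefore $\cC$ is a real analytic set near each of its points other than $w$.

\medskip\noindent$\bullet$ {\bf Step 2: compactness.} Along an arc of solutions, testing the linearized equation with $u$ gives $\int u^p\dot u=0$. So $\int u^{p+1}$ is constant on $\cC$. Since $p$ is subcritical in dimension $N$, the blow-up argument of \cite{gs} bounds $\cC$ in $L^\infty$, and hence in $C^1$. By moving planes \cite{bf}, solutions in $X$ are decreasing in $|\z|$. These three facts imply that $u\to0$ as $|\z|\to\infty$, uniformly on $\cC$.

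By comparison, $u\le C_\sigma e^{-\sigma|\z|}$ for every $\sigma<1$. So $u^p\le Cw^q$ for some $q>1$, and $u=G(u^p)\le Cw$. Thus $\cC$ is relatively compact in $X$. A limit point is a solution with $\max u\ge1$ and $u_\theta\le0$ on the slab. By the strong maximum principle it either belongs to $\mathcal M$ or is independent of $\theta$, and then it equals $w$. Hence $\cC$ is compact.

\medskip\noindent$\bullet$ {\bf Step 3: parity.} Evaluation at finitely many points is injective on $\cC$. Otherwise we could find distinct $u_j,\tilde u_j\in\cC$ agreeing at the first $j$ points of a dense sequence. By the compactness of $h\mapsto G(w^ph)$, their normalized differences would subconverge in $X$ to a function of norm one vanishing on a dense set. So $\cC$ is homeomorphic to a compact subanalytic set, and we triangulate it with $w$ as a vertex.

If $x$ is interior to a simplex $\sigma$, then $\chi(\cC,\cC\setminus\{x\})=\sum_{\sigma'\supseteq\sigma}(-1)^{\dim\sigma'}$. By Sullivan's theorem, each $\sigma\ne\{w\}$ is a proper face of an even number of simplices. The vertex $w$ is a proper face of exactly one. So the number of pairs $\sigma\subsetneq\sigma'$ is odd. But each $\sigma'$ has $2^{\dim\sigma'+1}-2$ non-empty proper faces, which is even. This is a contradiction.
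\end{pf}

\subsection{Critical and supercritical exponents}\label{ss:super}

\begin{lem}\label{l:super}
If $N\ge3$ and $p\ge\frac{N+2}{N-2}$, then $\beta\not\equiv0$.
\end{lem}

\begin{pf}
Let $\cL=-\lambda\pa_\theta^2+\cL_0$ act on all of $L^2(\T\times\R^d)$. Its kernel is spanned by $Z\cos\theta$, $Z\sin\theta$ and the $d$ derivatives of $w$, so it has dimension $N+1$. Since $\cL$ has one negative eigenvalue and $\cL w=-(p-1)w^p$, it is non-negative on the functions orthogonal to $w^p$. In this proof we rescale the measure so that $\int w^{p+1}=1$, and we write $|\nabla h|^2=\lambda h_\theta^2+|\nabla_\z h|^2$.

Assume $\beta\equiv0$. Let $\psi=wF\in\ker\cL$ satisfy $\int w^{p+1}F^2=1$, and set $\kappa=\int w^{p+1}F^4$. Note that $F$ is bounded. For suitable $c,\theta_0\in\R$ and $\z_0\in\R^d$, the curve of solutions $t\mapsto u_{ct}(\theta+\theta_0,\z+t\z_0)$ has velocity $\psi$ at $t=0$. Let $\ddot u$ be its second derivative there. We differentiate \eqref{model} twice, and then a third time, testing the last equation with $\psi$. This gives
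\[
\cL\ddot u=p(p-1)w^pF^2,\qquad 3\int w^pF^2\,\ddot u+(p-2)\kappa=0.
\]
Write $\ddot u=-pw+p(p-1)v_1$. Then $\cL v_1=w^p(F^2-1)$, and testing with $w$ shows that $v_1\perp w^p$. The second identity becomes
\begin{equation}\label{third}
-3p+3p(p-1)\langle\cL v_1,v_1\rangle+(p-2)\kappa=0.
\end{equation}

The function $v_2=w(F^2-1)$ is also orthogonal to $w^p$, and $\langle\cL v_1,v_2\rangle=\kappa-1$. Testing $\cL(wF)=0$ with $wF^3$ gives $3\int w^2F^2|\nabla F|^2=(p-1)\kappa$. Therefore
\[
\langle\cL v_2,v_2\rangle=\int w^2|\nabla F^2|^2-(p-1)\int w^{p+1}(F^2-1)^2=\frac{p-1}3(\kappa+3).
\]
By \eqref{third} and the Cauchy--Schwarz inequality for the form of $\cL$,
\begin{equation}\label{cs}
0\ge-3p+9p\frac{(\kappa-1)^2}{\kappa+3}+(p-2)\kappa=\frac{2\kappa}{\kappa+3}\big[(5p-1)\kappa-(9p+3)\big].
\end{equation}
The function $\frac{9p+3}{5p-1}$ is decreasing, so our assumption on $p$ gives
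\begin{equation}\label{kurt}
\kappa\le\frac{9p+3}{5p-1}\le\frac{3(N+1)}{N+3}.
\end{equation}

Now let $wF_0,\dots,wF_N$ be a basis of $\ker\cL$, with the $F_j$ orthonormal for the weight $w^{p+1}$. Take $F=\sum c_jF_j$ and average over $c\in S^N$. The mean value of $\kappa$ is
\[
\frac3{(N+1)(N+3)}\int w^{p+1}\Big(\sum_jF_j^2\Big)^2\ge\frac{3(N+1)}{N+3}.
\]
Hence equality holds in \eqref{kurt} and \eqref{cs} for every $F$. So $v_1$ is a multiple of $v_2$ modulo $\ker\cL$.

We apply this to the translations in $\z_1$. The kernel contains no non-zero function which is even in $\z$ and independent of $\theta$, so
\[
\pa_1^2w=c'w+c''(\pa_1w)^2/w
\]
for some constants $c',c''$. Since $d\ge2$, we can restrict this identity to $\{\z_1=0\}$, and we find $w'(r)=c'rw(r)$. This contradicts $w'/w\to-1$.
\end{pf}

\section{Analysis of the linearized operator}\label{s:lin}

We return to arbitrary $k$, and regard $L_\e$ as a self-adjoint operator on $L^2(\Om_\e)$ with Neumann conditions. Let $\cV_\e$ be its spectral subspace for $[-\e^3,\e^3]$, and let $\Pi$ be the orthogonal projection onto $\cV_\e$. We also set
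\[
\cR_I=\{\e:\ L_\e\text{ has an eigenvalue in }(-\e^I,\e^I)\}.
\]

We need some standard estimates. Since the potential is bounded, $L_\e$ has $O(\e^{-N})$ eigenvalues below $\frac12$. Testing with exponential weights, one finds for a normalized eigenfunction with eigenvalue $\mu$
\begin{equation}\label{agmon}
|\phi|+|\nabla\phi|\le Ce^{-\sigma\dist(x,K/\e)},
\end{equation}
uniformly as long as $1-\mu-\sigma^2$ stays above a positive constant. By the min-max principle, the eigenvalues below $\frac12$ therefore change only by $O(\e^\infty)$ if the domain or the metric is modified outside $\{|\z|\le R_\e/2\}$. Local elliptic estimates give $\|\phi\|_\infty\le C(\|L_\e\phi\|_\infty+\|\phi\|)$, and $\|\phi\|_\infty\le C\|\phi\|$ on $\cV_\e$. Hence, as operators on $L^\infty$ and for $\e$ small,
\begin{equation}\label{inv}
\|L_\e^{-1}(1-\Pi)\|\le\e^{-N-3},\qquad\|L_\e^{-1}\|\le\e^{-N-I}\quad\text{if }\e\notin\cR_I.
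\end{equation}

\subsection{Resonant eigenfunctions}

\begin{pro}\label{p:eig}
Let $\phi\in\cV_\e$ with $\|\phi\|=1$, and let $f(y)=\int\chi_\e\phi Z\,d\z$. Then, uniformly in $\phi$ as $\e\to0$,
\[
\|\phi-\chi_\e fZ\|_{H^1}\to0,\qquad\|\Delta_yf+\lambda f\|\to0.
\]
\end{pro}

\begin{pf}
The function $\phi$ is bounded in $H^2$, and it is $O(\e^\infty)$ outside $\Sigma_\e$. On each fibre we decompose, according to the spectrum of $\cL_0$,
\[
\chi_\e\phi=fZ+b^i\pa_iw+\phi^\perp.
\]
By \eqref{metric}, $\|(-\Delta_y+\cL_0)(\chi_\e\phi)\|=O(\e R_\e)$, where $\Delta_y$ is the horizontal Laplacian of the normal connection. This operator preserves the decomposition and is coercive on the third component. So $\|\phi^\perp\|_{H^1}$, $\|\Delta_yf+\lambda f\|$ and $\|\Delta_yb\|$ tend to zero. It remains to prove that $\|b\|\to0$.

We first show that $\|\nabla_yb\|\le C\e$. In a local frame put $W_i=\pa_iU_\e$; this function satisfies the Neumann condition. Write $\Delta=g^{AB}\pa^2_{AB}+c^B\pa_B$. By \eqref{metric}, $\pa_ic^B$ and the $\z\z$ entries of $\pa_ig^{AB}$ are of order $\e^2$. The other entries of $\pa_ig^{AB}$ multiply $y$-derivatives of $U_\e$, which are $\cO(\e^2)$. Differentiating $S(U_\e)=\cO(\e^\infty)$, we thus get $L_\e W_i=\cO(\e^2)$.

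Let $\eta(\oy)$ be a cutoff function in the chart and let $h^i=\eta^2b^i$. By Green's formula,
\[
\int\nabla h^i\cdot(W_i\nabla\phi-\phi\nabla W_i)=\int h^i(W_iL_\e\phi-\phi L_\e W_i)=O(\e^2).
\]
Since $h$ depends only on $y$, the left-hand side equals $c_0\int\nabla_yh^i\cdot\nabla_yb^i+O(\e\|\nabla_yh\|)$, where $c_0=\int_{\R^d_+}(\pa_1w)^2$. As $|\nabla_y\eta|\le C\e$, we obtain $\|\eta\nabla_yb\|^2\le C\e\|\eta\nabla_yb\|+C\e^2$, which proves the claim. Thus $\ov b(\oy)=\e^{-k/2}b(\oy/\e)$ is bounded in $H^1(K)$.

Next, fix a smooth normal section $\Psi$. Carry out Step 1 of Proposition \ref{p:formal} with $a=0$ and $K'=K_{\e(\Phi+t\Psi)}$, and sum and cut off the series as before. Let $T_\Psi=\cO(1)$ be the derivative at $t=0$ of the resulting function on $\Om_\e$. It satisfies the Neumann condition, and by \eqref{P}
\[
L_\e T_\Psi=-\e^2\frac{\sigma_0}{c_0}(\JJ\Psi)^i\pa_iw+\cO(\e^3).
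\]
Since $|\langle\phi,L_\e T_\Psi\rangle|\le\e^3\|T_\Psi\|\le C\e^{3-k/2}$, we get $\int_K\ov b\cdot\JJ\Psi=O(\e)$. The operator $\JJ$ is onto, so $\ov b$ tends weakly to zero. By Rellich's theorem it tends to zero in $L^2$.
\end{pf}

\begin{cor}\label{c:meas}
For $I\ge4$ and $r$ small, $|\cR_I\cap(0,r)|\le C_Ir^{I+1-N}$.
\end{cor}

\begin{pf}
Scale $L_\e$ back to the fixed domain $\Om$. Its ordered eigenvalues $\mu_j(\e)$ are locally Lipschitz. For almost every $\e$, $\mu_j'$ is the expectation of the derivative of the operator on some normalized eigenfunction $\phi$, see \cite{ka}. At a fixed point of $\Om$ we have $\e\pa_\e\z=-\z-\Phi_0+o(1)$. Put $V=pw^{p-1}$. If $|\mu_j|\le\e^3$, Proposition \ref{p:eig} gives
\begin{align*}
\e\mu_j'&=2\|\nabla\phi\|^2+\int_{\Sigma_\e}(\z+\Phi_0)\cdot\nabla V\,\phi^2+o(1)\\
&=2\lambda+\int_{\R^d_+}\big(2|\nabla Z|^2+\z\cdot\nabla V\,Z^2\big)+o(1).
\end{align*}
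The last integral vanishes, because the Rayleigh quotient of $\cL_0$ is stationary under dilations of $Z$.

So on $[r/2,r]$ we have $\mu_j'\ge\lambda/r$ almost everywhere on the set where $|\mu_j|\le(r/2)^3$. The set where $|\mu_j|\le r^I$ then has measure at most $2r^{I+1}/\lambda$. Only $O(r^{-N})$ indices $j$ occur. Summing over dyadic intervals gives the estimate for $I\ge N$, and for $I<N$ it is trivial.
\end{pf}

\subsection{The case of a curve}

\begin{pro}\label{p:curve}
Let $k=1$, let $K$ be connected, and let $\e\in\cR_4$ be small. Then $\dim\cV_\e=2$, and the integer $j$ of Subsection \ref{ss:sum} can be chosen so that $|\tau(0)|\le C\e^4$. Moreover, the single-valued function $\tilde\Xi=e^{-i\tau(0)s/(\e\ell)}\Xi$ satisfies
\begin{equation}\label{iso}
\|\Pi\re(z\tilde\Xi)\|\ge C^{-1}\e^{-1/2}|z|\qquad\text{for all }z\in\mathbb C.
\end{equation}
\end{pro}

\begin{pf}
For a real $\phi\in\cV_\e$ with $\|\phi\|=1$, consider the Wronskian
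\[
\mathcal W(y)=\int_{\R^d_+}\sqrt{|g|}\,g^{yB}(\Xi\,\pa_B\phi-\phi\,\pa_B\Xi)\,d\z,\qquad0\le y\le\ell/\e.
\]
By \eqref{Xi}, $\mathcal W=e^{i\Theta}(f'-i\sqrt\lambda f)+O(\e)$ in $L^2(dy)$. The function $f$ is real, and $\|f\|\to1$ by Proposition \ref{p:eig}. Hence $\sup|\mathcal W|\ge C^{-1}\e^{1/2}$. On the other hand $\mathcal W'=\int\sqrt{|g|}(\phi L_\e\Xi-\Xi L_\e\phi)\,d\z$, so
\begin{equation}\label{var}
\int_0^{\ell/\e}|\mathcal W'|\le C\e^{-1/2}\big(\|L_\e\phi\|+\e^4\big)\le C\e^{5/2}.
\end{equation}
It follows that $|\mathcal W(0)|\ge C^{-1}\e^{1/2}$. The real linear map $\phi\mapsto\mathcal W(0)\in\mathbb C$ is therefore injective, and $\dim\cV_\e\le2$.

Now take for $\phi$ an eigenfunction with eigenvalue in $(-\e^4,\e^4)$. Since $\mathcal W(\ell/\e)=e^{i\vartheta(\e,0)/\e}\mathcal W(0)$, estimate \eqref{var} gives $|e^{i\vartheta(\e,0)/\e}-1|\le C\e^3$. This is the bound on $\tau(0)$.

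Consequently $\|L_\e\tilde\Xi\|\le C\e^{7/2}$, and so $\|(1-\Pi)\tilde\Xi\|\le C\e^{1/2}$. Since $\|\re(z\tilde\Xi)\|\ge C^{-1}\e^{-1/2}|z|$, we obtain \eqref{iso}, and also $\dim\cV_\e\ge2$.
\end{pf}

\section{Proof of Theorems \ref{t:1} and \ref{t:3}}\label{s:pf}

A solution $u$ of \eqref{tpe} which is uniformly close to $U_\e$ is positive, by the maximum principle. Also, $u^{p-1}\le\frac14$ outside a tube of fixed radius around $K/\e$. Test the equation with $ue^{2\varphi}$, where $\varphi=\frac14(\dist(\cdot,K/\e)-|\cdot-x_0|)$. This gives $\int u^2e^{2\varphi}\le C$, and hence $u(x_0)\le Ce^{-\dist(x_0,K/\e)/4}$. If $u-U_\e=O(\e^\infty)$, the same is true of all its derivatives where $|\z|$ is bounded. Thus \eqref{follow} implies \eqref{conc}.

\subsection{Proof of Theorem \ref{t:3}}\label{ss:nonres}

Fix $J$ and let $\e\notin\cR_J$. Take $I$ with $\gamma I>N+J$. By \eqref{lip} and \eqref{inv}, the map $\phi\mapsto L_\e^{-1}(\cN(\phi)-S(U_\e))$ is a contraction of $\{\|\phi\|_\infty\le\e^I\}$ when $\e$ is small. By \eqref{split}, its fixed point gives a solution of \eqref{tpe}.

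In particular there are numbers $r_J\downarrow0$ such that, for $\e<r_J$ and $\e\notin\cR_J$, there is a solution within $\e^J$ of $U_\e$. We use it for $\e\in[r_{J+1},r_J)$, and we set $\cR=\bigcup_J\big(\cR_J\cap[r_{J+1},r_J)\big)$. Then \eqref{follow} holds outside $\cR$. Since $\cR\cap(0,r_J)\subseteq\cR_J$ for every $J$, Corollary \ref{c:meas} gives the measure estimate.\hfill\rule{2mm}{2mm}

\subsection{Proof of Theorem \ref{t:1}}

By the same diagonal argument, it is enough to prove the following: for each large $I$ and all sufficiently small $\e$, there is a solution within $\e^{I-N-3}$ of $U_\e$. For $\e\notin\cR_4$ this was done in Subsection \ref{ss:nonres}. So let $\e\in\cR_4$, and choose $j$ as in Proposition \ref{p:curve}.

\medskip\noindent$\bullet$ {\bf Step 1: choice of the amplitude.} By Corollary \ref{c:twist}, $|\pa_a^{m_0}\vartheta|\ge C^{-1}$ near $(0,0)$. Taking a finite difference of order $m_0$ of $\tau$ on $[\frac12\e^I,\e^I]$, we find $a_*$ in this interval with
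\begin{equation}\label{astar}
|\tau(a_*)|\ge C^{-1}\e^{m_0I}.
\end{equation}
For $a\le a_*$ we have $|\tau(a)|\le C\e^4$. So \eqref{error} applies on the disc $\{|z|\le a_*\}$, where $\|S(U_{\e,z})\|_\infty\le C\e^{I+4}$.

\medskip\noindent$\bullet$ {\bf Step 2: reduction to the disc.} With $h_z=U_{\e,z}-U_\e$, formula \eqref{split} gives
\[
S(U_{\e,z}+\phi)=S(U_{\e,z})+L_\e\phi-\big[\cN(h_z+\phi)-\cN(h_z)\big].
\]
By \eqref{lip}, on the ball $\{\|\phi\|_\infty\le\e^{I-N-2}\}$ the bracket has Lipschitz constant at most $\e^{2N+4}$, provided $I$ is large. Using \eqref{inv} and the contraction principle, we find $\phi_z\perp\cV_\e$ in this ball, continuous in $z$, such that
\[
(1-\Pi)S(U_{\e,z}+\phi_z)=0,\qquad\|\phi_z\|_\infty\le2\e^{-N-3}\|S(U_{\e,z})\|_\infty.
\]
It remains to find a zero of the continuous map $\mathcal G(z)=\Pi S(U_{\e,z}+\phi_z)$, which takes values in the plane $\cV_\e$. Since $\Pi L_\e\phi_z=0$ and $|\Om_\e|\le C\e^{-N}$,
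\begin{equation}\label{red}
\|\mathcal G(z)-\Pi S(U_{\e,z})\|\le\e\|S(U_{\e,z})\|_\infty.
\end{equation}

\noindent$\bullet$ {\bf Step 3: the degree.} Let $z=a_*e^{i\theta_0}$. By \eqref{astar}, the term $\cO(\e^\infty)$ in \eqref{error} can be absorbed in $a_*\tau(a_*)\cO(\e)$. The phase \eqref{phase} differs from that of $e^{i\theta_0}\tilde\Xi$ by $O(\e^{I-1})$. So \eqref{error} and \eqref{red} yield
\[
\mathcal G(z)=-\frac{2\sqrt\lambda}\ell\,a_*\tau(a_*)\Big(\Pi\re(e^{i\theta_0}\tilde\Xi)+O(\e^{1/2})\Big)\qquad\text{in }L^2(\Om_\e).
\]
By \eqref{iso}, the first term in the parentheses has norm at least $C^{-1}\e^{-1/2}$. Hence on the circle $\{|z|=a_*\}$ the map $\mathcal G$ is homotopic, without zeros, to a linear isomorphism $\mathbb C\to\cV_\e$. Its degree is $\pm1$, so it vanishes at some $z$ in the disc. The function $U_{\e,z}+\phi_z$ is the required solution.\hfill\rule{2mm}{2mm}

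\section{Proof of Theorem \ref{t:2}}\label{s:ex}

Now $k\ge2$ and $n\ge1$. We write $x=(x',x'')\in\R^{k+1}\times\R^n$ and start from
\[
\Om^0=\{|x'|^2+\tfrac14|x''|^2<1\},\qquad K=S^k\times\{0\}.
\]
The sphere $K$ is totally geodesic in $\pa\Om^0$. Its Jacobi operator is $-\Delta_{S^k}-\frac k4$, which is invertible. Let $\cH_l$ be the space of homogeneous harmonic polynomials of degree $l$ in $x'$. For an integer $M\ge5$ and a small $P\in\cH_2$ we define
\[
F_P(x)=x+|x''|^{2M}P(x')\,(x',0),\qquad\Om^1=F_P(\Om^0).
\]
This deformation changes neither $K$, nor its second fundamental form, nor $\JJ$. For both domains $\Phi=0$, by the symmetry $x''\mapsto-x''$.

We denote by $Y_l\in\cH_l$ the zonal harmonic about the $x_1$ axis which is positive at $x_1=1$ and has norm one in $L^2(S^k)$. We fix $P=\eta_0\big(x_1^2-\frac{|x'|^2}{k+1}\big)$, with $\eta_0>0$ so small that $\pa\Om^1$ has positive principal curvatures.

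\subsection{A simple resonance}

\begin{pro}\label{p:simple}
One can choose $M\ge5$ so that the following holds, with $q=2M+2$. Let $\Om$ be a smooth bounded domain which coincides with $\Om^1$ near $K$. For every large even $l$ there is $\e=(\sqrt\lambda+o(1))/l$ such that $0$ is a simple eigenvalue of $L_\e$, and the only one in $[-\e^q,\e^q]$. A normalized eigenfunction $\psi$ satisfies
\begin{equation}\label{psi}
\|\psi-\e^{k/2}\chi_\e Y_lZ\|_{H^2}\to0,\qquad\int_{\Sigma_\e}U_\e^{p-2}\psi^3\ge C^{-1}\e^{3/2}.
\end{equation}
\end{pro}

The choice of $M$ requires a lemma. Let $\xi$ be the decaying radial solution of $\cL_0\xi=p(p-1)w^{p-2}Z^2$. With $\varrho=|\z'|^{2M}$, put
\[
\mathfrak b(u,v)=\int_{\R^d_+}\nabla\varrho\cdot(\pa_{\z_d}u\,\nabla v+\pa_{\z_d}v\,\nabla u),\qquad\kappa_M=\mathfrak b(Z,Z)+\mathfrak b(w,\xi).
\]

\begin{lem}\label{l:mom}
There is $M\ge5$ with $\kappa_M\ne0$.
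\end{lem}

\begin{pf}
In polar coordinates, $\kappa_M$ is a positive multiple of $\int_0^\infty(Z'^2+w'\xi')r^{2M+d-2}dr$. Suppose all these integrals vanish. The cosine transform of the exponentially decaying function $(Z'^2+w'\xi')r^{d+8}$ is analytic and has zero Taylor series, so $\xi'=Z'^2/|w'|$. Then $-\xi=e^{-(\sigma+o(1))r}$ with $\sigma=2\sqrt{1+\lambda}-1>1$.

Since $w^{p-2}Z^2=e^{-(\sigma+p-1+o(1))r}=o(|\xi|)$, the equation for $\xi$ gives $\Delta\xi=(1+o(1))\xi$. By comparison, the positive function $-\xi$ is at least $e^{-(1+o(1))r}$. This is a contradiction.
\end{pf}

\noindent{\sc Proof of Proposition \ref{p:simple}.} We take $M$ from Lemma \ref{l:mom} and set $\delta=\e^{2M-1}$. A superscript $0$ refers to the ellipsoid.

\medskip\noindent$\bullet$ {\bf Step 1: the ellipsoid.} The function $U^0_\e$ is invariant under $O(k+1)$. On products $Y(\oy)\varphi(|x'|,x'')$ with $Y\in\cH_l$, the operator $L_\e^0$ acts on $\varphi$ with the additional potential $l(l+k-1)/|x'|^2$. Let $\mu_l(\e)$ be the lowest eigenvalue of this reduced operator and $\varphi_l>0$ its eigenfunction. Since $|x'|\le1/\e$ on $\Om^0_\e$, we have $\mu_{l+1}-\mu_l\ge(2l+k)\e^2$.

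When $\e l$ is bounded, the reduced operator minus $\e^2l^2$ converges to $\cL_0$ near $K/\e$, and its potential is at least $\frac12$ far from $K/\e$. By localization and the min-max principle, $\mu_l=\e^2l^2-\lambda+o(1)$ and the second eigenvalue is at least $\e^2l^2-o(1)$. Also, after normalization, $\varphi_l\to Z$ in $C^1_{loc}$ with uniform exponential decay.

By continuity there is an interval of values $\e=(\sqrt\lambda+o(1))/l$ on which $|\mu_l|\le\delta/\e$, and at whose endpoints $\mu_l=\pm\delta/\e$ with opposite signs. From now on $\e$ lies in this interval. If $\cV^0_\e$ contains a non-zero function of degree $l'$, then $\e l'\to\sqrt\lambda$ by Proposition \ref{p:eig}. Its eigenvalue must then be $\mu_{l'}$, and the spacing forces $l'=l$. So $\cV_\e^0=\cH_l\,\varphi_l$.

\medskip\noindent$\bullet$ {\bf Step 2: the first order perturbation.} We pull back the problem by $F_P$, scaled to $\Om^0_\e$. For the moment $P$ is any small element of $\cH_2$. Up to terms of order $\e\delta$, with polynomial growth in $\z$, the differential of this map is $\text{Id}-\delta P(\oy)\,e_d\otimes\nabla\varrho$. To this order the volume element is unchanged, and the Dirichlet form on each fibre changes by $\delta P(\oy)\mathfrak b$.

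The pulled back formal solution is even in $\z'$. Since $\cL_0$ is invertible on such functions, it is determined recursively by the pulled back equation. Hence on $\Sigma_\e$ it equals $U^0_\e+\delta V_P+O(\delta^2R_\e^C)w$, where $V_P$ is linear and $O(k+1)$-equivariant in $P$. The leading term of $V_P$ is $P(\oy)\dot w$, where $\langle\cL_0\dot w,v\rangle=-\mathfrak b(w,v)$ in the weak sense for all $v\in H^1(\R^d_+)$.

By the remark after \eqref{agmon}, we may cut off the perturbation between $|\z|=R_\e/2$ and $|\z|=R_\e$. As forms on $H^1(\Om_\e^0)$, the quadratic form of $L_\e$ then becomes
\[
Q^0+\delta Q_P+O(\delta^2R_\e^C),\qquad Q_P=O(R_\e^C),
\]
with $Q_P$ linear and equivariant in $P$. The $L^2$ product changes by $O(\delta R_\e^C)$.

Up to a factor there is only one invariant trilinear form on $\cH_2\times\cH_l\times\cH_l$, because three traceless symmetric tensors of these ranks have only one complete contraction. Therefore, exactly,
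\[
Q_P(\e^{k/2}Y\varphi_l)=\kappa(\e,l)\int_{S^k}PY^2\qquad\text{for }Y\in\cH_l.
\]
The leading terms found above show that
\[
\kappa(\e,l)\to\mathfrak b(Z,Z)-p(p-1)\int_{\R^d_+}w^{p-2}\dot wZ^2=\kappa_M\ne0.
\]

\noindent$\bullet$ {\bf Step 3: splitting of the eigenvalue.} Under the rotations fixing the $x_1$ axis, $\cH_l$ splits into types $i=0,\dots,l$, and type $0$ is spanned by $Y_l$. The form $\int x_1^2Y^2$ is diagonal in this splitting. By the three-term recurrence for Gegenbauer polynomials, its eigenvalue on type $i$ is
\[
\frac{2l(l+k-1)+k-3-2i(i+k-2)}{(2l+k+1)(2l+k-3)}.
\]
So for our choice of $P$, the function $Y_l\varphi_l$ corresponds to an extreme simple eigenvalue of $\delta Q_P$ on $\cV^0_\e$, at distance at least $C^{-1}\delta\e^2$ from the others.

For $|\mu|\le\frac12\e^3$, the form $Q^0-\mu$ has an inverse of norm $O(\e^{-3})$ on the orthogonal complement of $\cV_\e^0$. Eliminating this component, we see that the eigenvalues of $L_\e$ in $[-\frac12\e^3,\frac12\e^3]$ are those of $\mu_l+\delta Q_P|_{\cV_\e^0}$, up to $O(\delta^2\e^{-4})=o(\delta\e^2)$.

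The zonal one is thus simple, continuous in $\e$, and at distance at least $C^{-1}\delta\e^2\gg\e^q$ from the rest of the spectrum. It equals $\mu_l+O(\delta)$, so it vanishes at some point of our interval. Its pulled back eigenfunction is within $O(\delta\e^{-6})=O(\e^3)$ of $\psi^0=\e^{k/2}Y_l\varphi_l$ in $L^2$. This gives the first assertion of \eqref{psi} in $L^2$. It then holds in $H^2$, because $\|L_\e(\e^{k/2}\chi_\e Y_lZ)\|\to0$.

\medskip\noindent$\bullet$ {\bf Step 4: the cubic integral.} Let $\varsigma=\frac{k-1}2>0$. For even $l$, Dougall's formula \cite[Section 6.8]{aar} gives, for the Gegenbauer polynomials $C_l^\varsigma$,
\[
\int_{-1}^1(C_l^\varsigma)^3(1-t^2)^{\varsigma-\frac12}dt=c_k\frac{\Gamma(\frac{3l}2+2\varsigma)}{\Gamma(\frac{3l}2+\varsigma+1)}\left(\frac{\Gamma(\frac l2+\varsigma)}{\Gamma(\frac l2+1)}\right)^3\asymp l^{4\varsigma-4},
\]
with $c_k>0$. The squared norm of $C_l^\varsigma$ is of order $l^{2\varsigma-2}$. Hence $\int_{S^k}Y_l^3\asymp l^{(k-3)/2}$, and $\int_{\Sigma_\e}(U_\e^0)^{p-2}(\psi^0)^3\asymp\e^{3/2}$.

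By \eqref{agmon} with $\sigma$ close to $1$, the function $w^{p-2}(|\psi|+|\psi^0|)$ is bounded on $\Sigma_\e$. So replacing $U_\e^0,\psi^0$ by $U_\e,\psi$ changes the integral by $O(\e^3)$.\hfill\rule{2mm}{2mm}

\subsection{The obstruction}

Let $\Om,l,\e,\psi$ be as in Proposition \ref{p:simple}. The function $w'Z'+(w-w^p)Z$ is negative near $\z=0$. So we can fix a smooth $\eta(\z)\ge0$, with compact support not containing the origin, such that
\[
c_*:=-\int_{\{\z_d=0\}}\eta\,\big(w'Z'+(w-w^p)Z\big)\,d\z'>0.
\]
The vector field $\mathcal X=\e^{k/2}Y_l(\oy)\eta(\z)\pa_{\z_d}$ on $\ov\Om_\e$ vanishes near $K/\e$. It is bounded in $H^1$ and in every $C^j$, uniformly in $l$. We fix an integer $m_1$ with $\gamma m_1\ge q+N$.

\begin{lem}\label{l:obs}
Let $I\ge2q+2$ and $t=-\e^I$. If $l$ is large enough, the equation $S(u)=0$ on $(\mathrm{id}+t\mathcal X)(\Om_\e)$, with Neumann conditions, has no solution with
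\[
\|u\circ(\mathrm{id}+t\mathcal X)-U_\e\|_\infty\le\e^{m_1}.
\]
\end{lem}

\begin{pf}
Let $J_t$ be the energy functional of the deformed domain, pulled back to $\Om_\e$, and let $dV_t$ be the pulled back volume element. Then $\|J_t'(U_\e)\|_{(H^1)^*}\le C|t|$, and $J_t''(U_\e)-J_0''(U_\e)=O(t)$ as forms on $H^1$. The derivative of $J_t'(U_\e)\psi$ at $t=0$ is
\begin{multline*}
-\int_{\pa\Om_\e}(\mathcal X\cdot\nu)\big(\nabla U_\e\cdot\nabla\psi+(U_\e-U_\e^p)\psi\big)\\
-J_0''(U_\e)[\mathcal X\cdot\nabla U_\e,\psi]-J_0'(U_\e)[\mathcal X\cdot\nabla\psi].
\end{multline*}
The second term is zero and the third is $O(\e^\infty)$. The first tends to $c_*$, by \eqref{psi}. Hence
\begin{equation}\label{force}
J_t'(U_\e)\psi=(c_*+o(1))\,t.
\end{equation}

Suppose that $U_\e+\phi$ is a pulled back solution with $\|\phi\|_\infty\le\e^{m_1}$. Then
\begin{equation}\label{weak}
J_t'(U_\e)v+J_t''(U_\e)[\phi,v]=\int\cN(\phi)v\,dV_t\qquad\text{for all }v\in H^1(\Om_\e).
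\end{equation}
Write $\phi=x\psi+\phi^\perp$ with $x\in\R$ and $\phi^\perp\perp\psi$. We have $|x|\le\|\phi\|=o(1)$. The spectral gap, \eqref{lip} and \eqref{weak} give
\[
\|\phi^\perp\|_{H^1}\le C\e^{-q}\big(|t|+(|t|+\e^{\gamma m_1})\|\phi\|_{H^1}\big),
\]
and therefore
\begin{equation}\label{perp}
\|\phi^\perp\|_{H^1}\le C\e^{-q}|t|+\e^2|x|.
\end{equation}
Now take $v=\psi$ in \eqref{weak}. By \eqref{force}, the left-hand side is $-(c_*+o(1))|t|$.

On the right-hand side, the complement of $\Sigma_\e$ contributes $O(\e^\infty)$. In $\Sigma_\e$, considering separately $|\phi|\le\frac12U_\e$ and $|\phi|>\frac12U_\e$, we find
\[
\Big|\cN(\phi)-\tfrac{p(p-1)}2U_\e^{p-2}\phi^2\Big|\le C\big(1+U_\e^{p-2-\gamma/2}\big)|\phi|^{2+\gamma/2}.
\]
Since $p-2-\frac\gamma2>-1$, estimate \eqref{agmon} shows that $(1+U_\e^{p-2-\gamma/2})|\psi|$ is bounded on $\Sigma_\e$. Using \eqref{psi}, then \eqref{perp} and Young's inequality, we see that the right-hand side is at least
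\begin{multline*}
C^{-1}\e^{3/2}x^2-C\big(\e^2x^2+|x|\|\phi^\perp\|+\|\phi^\perp\|^2\big)-O(\e^\infty)\\
\ge-C\e^{-2q-3/2}t^2-O(\e^\infty)=-o(|t|).
\end{multline*}
This is a contradiction.
\end{pf}

\subsection{Construction of the domain}

Let $\ov U^1_\e$ be the approximate solution for $\Om^1$. We say that an embedding $F$ of $\ov{\Om^1}$ is \emph{obstructed at $\e$} if problem \eqref{pe} on $F(\Om^1)$ has no solution with $\|u\circ F-\ov U^1_\e\|_\infty\le\e^{m_1}$. For fixed small $\e$ this condition is open in the $C^3$ topology, by Schauder estimates and the Ascoli theorem.

We construct embeddings $F_j$, each equal to the identity near $K$, starting from $F_0=\mathrm{id}$. Given $F_{j-1}$, we apply Proposition \ref{p:simple} and Lemma \ref{l:obs} to $\Om=F_{j-1}(\Om^1)$, with $I\ge\max\{2q+2,j+3\}$ and $l$ large. This gives $\e_j<1/j$ such that
\[
F_j=F_{j-1}-\e_j^{I+1}\mathcal X(\cdot/\e_j)
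\]
is obstructed at $\e_j$. Here $l$ is so large that $F_{j-1}$ is the identity on the supports of $\ov U^1_{\e_j}$ and of the new term.

The new term has $C^{j+3}$ norm at most $C_j\e_j$, so it can be made as small as we wish. We can therefore arrange that $F_j$ converges in $C^\infty$ to an embedding $F$ which is obstructed at every $\e_j$, and so close to the identity that $\Om=F(\Om^1)$ is convex.

All derivatives of $F-\mathrm{id}$ vanish on $K$. Hence $K$ is totally geodesic and non-degenerate in $\pa\Om$. By Proposition \ref{p:formal}, the domains $\Om$ and $\Om^1$ have the same formal solution, so $\ov U_\e\circ F=\ov U^1_\e+O(\e^\infty)$. Discarding finitely many $j$, we obtain Theorem \ref{t:2} with $m=m_1+1$.\hfill\rule{2mm}{2mm}

\end{document}
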